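# Short Frege Proofs May Be Spacious: Exponential Length-Space Trade-offs up to Quadratic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The relation between proof length and proof space is well understood in resolution. For Frege systems, whose lines are arbitrary formulas over $\neg,\wedge,\vee$, no superpolynomial lower bound on length appears to be known once there is enough space to write down the input formula.

We prove exponential bounds of this kind. Tseitin formulas over 3-regular expanders on $n$ vertices have Frege refutations in total space $O(n)$, and also refutations in length $O(n\log n)$ and total space $O(n^2)$. We show that space $n^{2-\varepsilon}$ forces length $\exp(n^{\Omega(1)})$. This remains true if only the size of each line is bounded, with no restriction on formula depth or on the reuse of lines.

We also show that any $k$-CNF formula with a Frege refutation in length $L$ and total space $s$ has a sums-of-squares refutation of degree $O(s^{1/2+\varepsilon}\log L)$. Hence random 3-CNF formulas require exponential length in space $n^{2-\varepsilon}$, and their unrestricted Frege refutations have size at least $n^{2-o(1)}$.

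## 1 Introduction

An algorithm that declares a formula unsatisfiable implicitly produces a refutation of it. Its running time corresponds to the *length* of this refutation, and its memory to the *space* needed to verify it. A basic question about any method of reasoning is whether both resources can be kept small at once.

This question has mostly been studied for weak proof systems such as resolution, which underlies clause learning. Here we study it for *Frege systems* [CR79], the textbook propositional calculi, whose lines are formulas of any depth.

### 1.1 Previous Work

Proof space was introduced by Esteban and Torán [ET01] and by Alekhnovich et al. [ABRW02]. Nordström and Håstad [NH08] showed that formulas with resolution refutations of length $O(n)$ can require space $\Omega(\sqrt n)$. Ben-Sasson and Nordström obtained the optimal separation [BN08] and strong length-space trade-offs [BN11].

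These results concern space smaller than the input formula. Trade-offs for superlinear space were proved for resolution by Beame, Beck and Impagliazzo [BBI16], and for polynomial calculus by Beck, Nordström and Tang [BNT13].

Much less is known for Frege systems. Linear total space always suffices if length is ignored [ABRW02]. The best lower bound on proof size is quadratic, and comes from counting the subformulas of a deeply nested tautology (see [Bus95]). That argument gives nothing superlinear for refutations of a set of 3-clauses.

Two lines of work trade length against the size of individual lines.

- Pitassi, Ramakrishnan and Tan [PRT21] and Håstad and Risse [HR22] prove exponential bounds for Tseitin formulas when the lines also have small depth. These bounds do not reach logarithmic depth.
- De Rezende, Engström, Ghannane and Risse [dREGR26] prove superpolynomial bounds for tree-like semantic refutations of bounded line size. Their formulas are dense, and larger than the permitted lines.

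### 1.2 Questions Left Open by Previous Research

The last open problem in [NH08], attributed there to Ben-Sasson, asks whether a resolution refutation of length $L$ can always be replaced by one of length $\mathrm{poly}(L)$ in linear space. We consider the same question for Frege systems.

The difficulty is that with linear space a proof can write down the conjunction of all axioms, and this single line is already unsatisfiable. An argument that looks only at the Boolean functions computed by the lines therefore cannot give any lower bound. The usual syntactic alternative, the switching lemma, requires small depth.

### 1.3 Our Contribution

Our main result is an exponential lower bound for Frege refutations with lines of subquadratic size.

**Theorem 1.1.** *Let $F_n$ be unsatisfiable Tseitin formulas over a family of 3-regular expanders on $n$ vertices. For every Frege system over $\neg,\wedge,\vee$ and every $\varepsilon>0$ there is a $\delta>0$ such that, for large $n$, any refutation of $F_n$ in line size at most $n^{2-\varepsilon}$ has length at least $2^{n^\delta}$.*

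The refutations may be DAG-like and of any depth. To our knowledge, this is the first superpolynomial bound for Frege proofs of unrestricted depth whose lines may be larger than the input. The exponent 2 is optimal, and we obtain a negative answer to the question above.

**Corollary 1.2.** *The 3-CNF formulas $F_n$ have size $\Theta(n)$ and the following properties in every such Frege system.*

- *They can be refuted in length $O(n\log n)$ and total space $O(n^2)$ simultaneously.*
- *They can be refuted in total space $O(n)$.*
- *Any refutation in total space $n^{2-\varepsilon}$ has length $\exp(n^{\Omega(1)})$.*

Our second result is a trade-off that holds for all formulas.

**Theorem 1.3.** *Fix $k$, $\varepsilon>0$ and a Frege system over $\neg,\wedge,\vee$. If a $k$-CNF formula has a refutation in length $L\ge2$ and total space $s$, then it has a sums-of-squares refutation of degree $O(s^{1/2+\varepsilon}\log L)$.*

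**Corollary 1.4.** *Let $F$ be a random 3-CNF formula with $n$ variables and $Cn$ clauses, where $C$ is a constant. With high probability, any Frege refutation of $F$ in total space $s$ has length $\exp(\Omega(n/s^{1/2+\varepsilon}))$, and any Frege refutation of $F$ at all has size $\Omega(n^{2-\varepsilon})$. The same bounds hold for $F_n$.*

These results have two limits. They give no superquadratic size bound for unrestricted Frege proofs. They also depend on the connectives: implication may be added freely, but with an exclusive-or connective $F_n$ has short refutations in linear space.

## 2 Proof Overview and Paper Organization

Both proofs use the fact that a formula of size $t$ is approximated by a polynomial of degree $O(\sqrt t)$. Applied to a whole line this fact is useless, since the conjunction of all axioms is approximated by the zero polynomial. We therefore apply it only to small parts of a line, and follow the syntax when putting the parts together.

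### 2.1 Proof Idea for the General Trade-off

We cut a formula of size $s$ into constantly many pieces, approximate the way they are combined, and recurse. This gives a polynomial of degree $O(s^{1/2+\varepsilon})$.

We then prove within sums-of-squares that these polynomials respect the connectives. Each step is an inequality in constantly many real variables, so it has a certificate of constant degree. Substituting into such a certificate *adds* to the degree of the proof instead of multiplying it. A binary search through the refutation then takes $O(\log L)$ further steps.

The comparison of different ways of cutting a formula follows Reckhow's argument for balancing Frege proofs [Rec76]. Composing approximations with error reduction is standard (see [BNRW07]).

### 2.2 Proof Idea for the Line Size Bound

Binary search is not available when arbitrarily many lines may be stored. Instead, we apply random substitutions that turn a Tseitin formula into a smaller one, as in [PRST16, Hås21].

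Formulas shrink quadratically under random restrictions [Hås98] and under suitable projections [FMT21]. We show that they also do so *modulo the local parity constraints*. One substitution shrinks the graph by a factor $\ell^d$ and each line by a factor of about $\ell^{2d-6}$. For a single small piece this adapts Tal's Fourier argument [Tal14]. Cutting into pieces to obtain a small failure probability is an idea from [IMZ19].

After constantly many rounds, every subformula is represented by a shallow decision tree that rarely aborts. A last substitution removes all aborting branches, in the spirit of the fixing lemma of [PT19]. We finish with an evaluation argument like those for bounded-depth Frege [KPW95, PBI93].

### 2.3 Paper Organization

Section 3 gives definitions, and Section 4 states the known results we use. Theorem 1.3 is proved in Section 5. Sections 6–9 prove Theorem 1.1 and are independent of Section 5. Section 10 lists open problems.

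## 3 Formal Preliminaries

### 3.1 Frege Systems

Formulas are built from variables and the constants $0,1$ using $\neg$ and binary $\wedge,\vee$. The *size* $|\varphi|$ is the number of nodes. A *Frege system* is a finite, sound and implicationally complete set of rule schemes. We fix one throughout.

A *refutation* of a CNF formula $F$ is a sequence of sets of formulas, called *configurations*. It starts with the empty set and ends with a set containing $0$. Each step downloads a clause of $F$, infers a formula by a rule from formulas in the configuration, or erases a formula. We use four measures:

- The *length* is the number of downloads and inferences.
- The *size* is the total size of the formulas that these steps add.
- The *line size* is the largest size of any of these formulas.
- The *(total) space* is the largest total size of a configuration.

Any fixed sound scheme is derivable in $O(1)$ steps. We may therefore use it at a constant-factor cost in all four measures.

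### 3.2 Tseitin Formulas

For a graph $G$ and $x\in\mathbb F_2^{E(G)}$, let $\partial x(v)=\sum_{e\ni v}x_e$. The *cycle space* is $\mathcal Z(G)=\ker\partial$. Given a *charge* $\tau\in\mathbb F_2^{V(G)}$, the *Tseitin formula* is the CNF encoding of the constraints $\partial x(v)=\tau(v)$. For connected $G$ it is unsatisfiable exactly when the total charge is odd.

A family of graphs is a family of *expanders* if every set $U$ of at most half the vertices has $\Omega(|U|)$ outgoing edges.

### 3.3 Sums-of-Squares

For a clause $A$, let $p_A$ be the multilinear polynomial that is $1$ when $A$ is false and $0$ otherwise. We write $F\vdash_D P\ge0$ if

$$P=\sum_i u_i^2+\sum_{A\in F}h_Ap_A+\sum_j h_j(x_j^2-x_j)$$

with real polynomials and all summands of degree at most $D$. A *refutation of degree $D$* derives $-1\ge0$ in this way.

### 3.4 Cutting Formulas into Pieces

A *cut set* of $\varphi$ is a set $X$ of nodes containing the root. The *fragment* at $u\in X$ is the subformula at $u$, with a *hole* in place of each topmost node of $X$ strictly below $u$. The following lemma is standard.

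**Lemma 3.1.** *For every $\varphi$ and integer $t\ge1$ there is a cut set $X$ with $|X|\le12|\varphi|/t+6$ such that each fragment has at most $t$ nodes apart from its holes, and either has at most one hole or is a single binary gate.*

*Proof.* Going bottom-up, select a node whenever its subtree has at least $t/2$ nodes not yet cut off. There are then at most $t$ such nodes. This selects at most $2|\varphi|/t$ nodes. Add the root and close under lowest common ancestors, which at most doubles the count. Call the result $X'$, and let $X$ consist of $X'$ and all children of its nodes.

A fragment at a node of $X'$ is a single gate or a leaf. Any other fragment has all its holes in $X'$, so by closure it has at most one. ∎

For a fragment $\xi$ with one hole $y$, let $\xi^0$ and $\xi^1$ be the results of filling the hole with a constant. Then

$$\xi\equiv\xi^0\vee(\xi^1\wedge y)\qquad\text{or}\qquad\xi\equiv\xi^1\vee(\xi^0\wedge\neg y),\tag{3.1}$$

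according to whether the number of negations above the hole is even or odd.

The *pieces* of $\varphi$ are these formulas $\xi^0,\xi^1$ and the fragments without holes. Each has size at most $t+1$. Rewriting by (3.1) gives $\varphi\equiv T(f_1,\dots,f_j)$, where the $f_i$ are the pieces, $j\le2|X|$, and the *skeleton* $T$ is a read-once formula of size $O(|X|)$.

## 4 Review of Related Work

We use the following results without proof.

**Theorem 4.1** ([Rei11, BBCMW01], with standard error reduction). *There is a constant $C_0$ such that for every formula $f$ and integer $u\ge1$, some multilinear polynomial in the variables of $f$, of degree at most $C_0u\sqrt{|f|}$, is within $2^{-u}$ of $f$ on all Boolean inputs.*

**Theorem 4.2** ([Put93]). *Let $g_1,\dots,g_m\in\mathbb R[y_1,\dots,y_j]$, and let $M$ be the set of polynomials $\sigma_0+\sum_i\sigma_ig_i$ in which every $\sigma_i$ is a sum of squares. Suppose that $N-\sum_iy_i^2\in M$ for some $N$. Then $M$ contains every polynomial that is strictly positive on $\{y:g_1(y)\ge0,\dots,g_m(y)\ge0\}$.*

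**Theorem 4.3** ([Gri01, Sch08]). *Tseitin formulas over 3-regular expanders on $n$ vertices require sums-of-squares degree $\Omega(n)$. With high probability, so do random 3-CNF formulas with $n$ variables and $Cn$ clauses.*

**Theorem 4.4** ([KR96]). *For every family of bounded-degree expanders there is a constant $C$ such that, for large $n$, its members on $n$ vertices contain as a minor every graph with at most $n/\log^Cn$ vertices and edges.*

**Theorem 4.5** ([ABRW02]). *Every unsatisfiable CNF formula has a Frege refutation in total space linear in the size of the formula.*

## 5 Small-Space Frege Refutations Induce Sums-of-Squares Refutations

Fix $\varepsilon>0$ and a $k$-CNF formula $F$. Let $B\ge13$ be a large constant depending on $\varepsilon$, and put

$$b=25B,\qquad\eta=\frac1{200b},\qquad g(y)=\eta^2-y^2(1-y)^2.$$

A real vector $y$ is *nearly Boolean* if $g(y_i)\ge0$ for all $i$. Each coordinate is then within $2\eta$ of a bit, and we write $\bar y$ for the rounded vector. Conversely, $g$ is strictly positive within distance $\eta/2$ of a bit.

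Let $p$ be multilinear in at most $b$ variables, with values in $[-\frac1{10},\frac{11}{10}]$ on the cube. For nearly Boolean $y$, Lagrange interpolation gives

$$|p(y)-p(\bar y)|\le\tfrac65\big((1+4\eta)^b-(1-2\eta)^b\big)<\tfrac1{20}.\tag{5.1}$$

For large $N$ the univariate polynomial $N-y^2-g(y)$ is nonnegative, and hence a sum of squares. So Theorem 4.2 applies to any system of inequalities that includes $g(y_i)\ge0$ for every variable.

### 5.1 Polynomials for Formulas

We assign a cut set $X(\chi)$ and a polynomial $P_\chi$ to every formula $\chi$. If $|\chi|\le B$, then $X(\chi)$ consists of the root, and $P_\chi$ is the multilinear polynomial computing $\chi$.

If $|\chi|=n>B$, take $X(\chi)$ from Lemma 3.1 with $t=\lceil n/B\rceil$. Then $\chi\equiv T(f_1,\dots,f_j)$ with $|T|=O(B)$ and $j<b$. Every fragment has size at most $3n/B$ once its holes are filled with constants.

By Theorem 4.1 and (5.1), some polynomial of degree $O(\sqrt B)$ is within $1/4$ of $T(\bar y)$ at every nearly Boolean $y$. The map $z\mapsto3z^2-2z^3$ sends a point at distance $\gamma\le1/4$ from a bit to a point at distance at most $3.5\gamma^2$ from that bit. Applying it $O(\log\log B)$ times yields a polynomial $q_T$ with

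$$|q_T(y)-T(\bar y)|\le\eta/2\quad\text{for all nearly Boolean }y.\tag{5.2}$$

Its degree is $\sqrt B(\log B)^{O(1)}$, which is at most $(B/3)^{1/2+\varepsilon}$ for large $B$. Define

$$P_\chi=q_T(P_{f_1},\dots,P_{f_j}).$$

By induction, $P_\chi$ depends only on the variables of $\chi$, is within $\eta/2$ of $\chi$ on Boolean inputs, and has degree at most $B|\chi|^{1/2+\varepsilon}$. From now on, hidden constants may depend on $B$ and $k$.

### 5.2 Certified Relations

A *relation* is a Boolean function $R$ applied to a tuple $\chi_1,\dots,\chi_j$ of at most $b$ formulas. Let $\tilde R$ be the multilinear extension of $R$. The relation is *certified in degree $D$* if

$$F\vdash_D\tilde R(P_{\chi_1},\dots,P_{\chi_j})-\tfrac12\ge0.$$

The *defining relation* of a formula $\chi$ with $|\chi|>B$ is $\chi\leftrightarrow T(f_1,\dots,f_j)$.

**Lemma 5.1.** *For formulas of size at most $n$, the following hold in degree $O(n^{1/2+\varepsilon})$.*

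1. *The inequality $g(P_\chi)\ge0$ is derivable.*
2. *Every defining relation is certified.*
3. *A relation whose formulas mention $O(1)$ variables in total is certified if it holds under all assignments to these variables. So is the relation asserting a clause of $F$.*

*Proof.* A polynomial in $O(1)$ variables that is nonnegative on the cube is, modulo the Boolean axioms, the square of a polynomial of constant degree. Together with (5.1) this gives part 3, where for a clause $A$ we apply it to $P_A-\frac12+p_A$. It also gives part 1 when $|\chi|\le B$.

Now let $|\chi|>B$, with defining relation $R$. By (5.1) and (5.2), the polynomials $g(q_T(y))$ and $\tilde R(q_T(y),y)-\frac12$ are strictly positive at nearly Boolean $y$. By Theorem 4.2, each equals $\sigma_0(y)+\sum_i\sigma_i(y)g(y_i)$ for sums of squares $\sigma_i$. Their degrees are bounded by a constant, since there are finitely many skeletons.

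Substitute $y_i=P_{f_i}$ and insert the derivations of $g(P_{f_i})\ge0$. This adds $O(n^{1/2+\varepsilon})$ to the degree of those derivations. Since $|f_i|\le n/2$, the total is bounded by a geometric series. ∎

A *valuation* $\nu$ assigns a bit to every formula, and need not respect the connectives. A relation *follows formally* from others if every valuation satisfying them satisfies it.

**Lemma 5.2.** *Suppose that a relation follows formally from $O(1)$ relations certified in degree $D$, and that all formulas involved have size at most $n$. Then it is certified in degree $D+O(n^{1/2+\varepsilon})$.*

*Proof.* Introduce one real variable for each formula involved. Consider the nearly Boolean points $y$ at which $\tilde R_i-\frac12\ge0$ for every premise $R_i$. By (5.1), $\bar y$ satisfies the premises, and hence the conclusion $R$. So $\tilde R-\frac12>0$ at $y$.

Theorem 4.2 gives a certificate for this inequality. Only finitely many patterns of relations occur, so its degree is bounded by a constant. Substitute the polynomials $P_\chi$, and insert the certificates of the premises and of Lemma 5.1(1). ∎

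### 5.3 The Polynomials Respect the Connectives

Let $u$ be a node of $\chi$ with subformula $\psi$. Let $\chi^0$ and $\chi^1$ be obtained by replacing this subformula with a constant. The relation $\mathrm{Sub}(\chi,u)$ on $\chi,\psi,\chi^0,\chi^1$ says that

- $\nu(\chi)=\nu(\chi^{\nu(\psi)})$, and
- $\nu(\chi^0)\le\nu(\chi^1)$ if the number of negations above $u$ is even, and $\nu(\chi^0)\ge\nu(\chi^1)$ if it is odd.

**Lemma 5.3.** *If $|\chi|\le n$, then $\mathrm{Sub}(\chi,u)$ is certified in degree $O(n^{1/2+\varepsilon})$.*

*Proof.* For $n\le2B$ this is Lemma 5.1(3). For larger $n$, we show that $\mathrm{Sub}(\chi,u)$ follows formally from $O(1)$ relations of three kinds:

- the defining relations of $\chi,\psi,\chi^0,\chi^1$;
- relations giving the correct values of variable-free formulas;
- relations $\mathrm{Sub}(\xi,v)$ with $|\xi|\le n/2$.

The lemma then follows by Lemma 5.2 and induction. Let $\nu$ satisfy these relations.

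For a cut set $X$ of a formula $\xi$, define bits $\nu_X(v)$ for $v\in X$ bottom-up. Fill each hole $v'$ of the fragment at $v$ with the constant $\nu_X(v')$, and apply $\nu$ to the result. Write $\nu_X(\xi)$ for the bit at the root. Call $X$ *fine* if all filled fragments have size at most $n/2$. Supersets of fine sets are fine, and $X(\xi)$ is fine whenever $|\xi|\le n$.

Adding a node $v$ to a fine set changes none of the old bits. This is the first part of $\mathrm{Sub}$ for the filled fragment containing $v$. By passing to their union, we see that any two fine cut sets give the same bit at the root.

Next, $\nu(\xi)=\nu_{X(\xi)}(\xi)$ for each $\xi\in\{\chi,\psi,\chi^0,\chi^1\}$. This is trivial if $|\xi|\le B$. Otherwise the defining relation computes $\nu(\xi)$ through the skeleton. By the second part of $\mathrm{Sub}$ for the pieces, each expression (3.1) returns the value of the appropriately filled fragment. Filled single gates are variable-free, so they too have the values that the skeleton gives them.

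Now put $X=X(\chi)\cup\{u\}$. This set induces fine cut sets of all four formulas, and we may use them to compute all four values. We get $\nu(\psi)=\nu_X(u)$ and

$$\nu(\chi^{\nu(\psi)})=\nu_X(\chi)=\nu(\chi).$$

The computations of $\nu(\chi^0)$ and $\nu(\chi^1)$ differ only on the path from $u$ to the root, in at most one hole of each fragment. Applying the second part of $\mathrm{Sub}$ to these fragments in turn gives the required inequality.

All cut nodes used lie in $X(\chi)\cup X(\psi)\cup X(\chi^0)\cup X(\chi^1)\cup\{u\}$, which has constant size. So only $O(1)$ relations are needed, even counting all ways of filling the holes. ∎

**Corollary 5.4.** *For every formula of size at most $n$ with a top gate, the relation expressing this gate in terms of its immediate subformulas is certified in degree $O(n^{1/2+\varepsilon})$.*

*Proof.* For $\psi_1\wedge\psi_2$, put $a_i=\nu(\psi_i)$. Two instances of $\mathrm{Sub}$ give $\nu(\psi_1\wedge\psi_2)=\nu(a_1\wedge\psi_2)=\nu(a_1\wedge a_2)$, and the last formula is variable-free. The other gates are treated in the same way. Apply Lemma 5.2. ∎

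### 5.4 Wrapping up the Proof

*Proof of Theorem 1.3.* Keep each formula of the refutation in a fixed one of $s$ slots for as long as it is in memory, and fill empty slots with $1$. Let $\Phi_i$ be the balanced conjunction of the slots after step $i$. It has size $O(s)$, and there are at most $2L$ steps.

Step $i$ puts a formula $\psi'$ in one slot, with $\psi'=1$ for an erasure. Walking up the conjunction with Corollary 5.4 and Lemma 5.2, we certify $\Phi_{i-1}\to\psi$ for each formula $\psi$ in memory, and also $\Phi_{i-1}\wedge\psi'\to\Phi_i$. This takes degree $O(s^{1/2+\varepsilon}\log s)$.

If $\psi'$ is $1$ or an axiom, it is certified by Lemma 5.1(3). If it is inferred, then by soundness it follows formally from the premises and the $O(1)$ gate relations of the rule instance. In all cases $\Phi_{i-1}\to\Phi_i$ is certified in degree $O(s^{1/2+\varepsilon}\log s)$.

Combine these implications along a balanced binary tree, using Lemma 5.2 at each of the $O(\log L)$ levels. The formula $\Phi_0$ is variable-free and true, and the last configuration contains $0$. So the relation asserting the formula $0$ is certified, which means that we have derived $-\frac12\ge0$. The degree is $O(s^{1/2+\varepsilon}(\log s+\log L))$. Since $\varepsilon$ was arbitrary, the theorem follows. ∎

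Corollary 1.4 now follows from Theorem 4.3, because a refutation of size $S$ has length and space at most $S$.

## 6 Random Substitutions for Tseitin Formulas

We now start the proof of Theorem 1.1.

### 6.1 One Substitution

Let the vertices of $G$ be partitioned into connected *clouds*. Let $H$ be obtained by contracting each cloud and merging parallel edges. The edges of $G$ corresponding to $e\in E(H)$ form the *bundle* of $e$. A charge $\tau$ on $G$ induces a charge on $H$ by summing over clouds.

We need two cases. Here $I_\ell$ is the path on $\ell$ vertices, and products of graphs are Cartesian.

- **Product case.** $G=H\times I_\ell^{\,d}$, and the clouds are the copies of $I_\ell^{\,d}$. Put $p=\ell^{1-d}$.
- **Block case.** $G$ and $H$ are square grids, and the clouds are $a\times a$ blocks. Put $p=1/a$.

Make the following *choices* uniformly and independently. At each vertex $v$ of $H$, choose a *centre* $v^*$ in its cloud and an element of the cycle space of the cloud. At each edge $e$ of $H$, choose an edge $e^*$ of its bundle and an assignment of even weight to the bundle.

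For $e=uv$, let $\iota(e)$ be the following path from $u^*$ through $e^*$ to $v^*$. In each of the two clouds, it goes from the centre to the endpoint of $e^*$ by correcting one coordinate at a time. In the product case the coordinates are taken in a fixed order. In the block case, the coordinate along the common side of the two blocks comes first.

Every straight segment lies on a uniformly random line of its direction in the cloud. Hence any given edge of $G$ lies on $\iota(e)$ with probability at most $p$. We extend $\iota$ to a linear map $\mathbb F_2^{E(H)}\to\mathbb F_2^{E(G)}$.

Define $c\in\mathbb F_2^{E(G)}$ on the bundles by the chosen even assignments. Inside the cloud of $v$, take the first assignment that makes $\partial c=\tau$ at all vertices except possibly $v^*$, and add the chosen cycle. Such an assignment exists because the cloud is connected. The *random substitution* is

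$$\rho(z)=\iota z+c.$$

Let $\mathcal Z_0$ be the space of those elements of $\mathcal Z(G)$ that have even weight on every bundle. For $S\subseteq E(G)$, let $\lambda(S)$ be the number of edges $e$ such that $\iota(e)$ meets $S$.

**Lemma 6.1.**

1. *If $z$ satisfies the constraint of $v$, then $\rho(z)$ satisfies all constraints in the cloud of $v$.*
2. *On the edges touching the cloud of $v$, $\rho(z)$ depends only on the charges in this cloud, the values $z_e$ for $e\ni v$, and the choices at $v$ and at these edges $e$.*
3. *We have $\mathcal Z(G)=\iota\mathcal Z(H)\oplus\mathcal Z_0$, and given $\iota$, the vector $c$ is uniform on a coset of $\mathcal Z_0$. So if $z$ is a uniform solution on $H$, then $\rho(z)$ is a uniform solution on $G$, even given $\iota$.*
4. *If $H$ has maximum degree at most $\Delta$ and $\theta\ge1$, then $\mathbb E\,\theta^{\lambda(S)}\le\exp(\theta^{2\Delta}p|S|)$.*

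*Proof.* The constraints away from the centres always hold. The sum of $\rho(z)$ over the bundle of $e$ is $z_e$, so the constraints in a cloud add up to the constraint of $v$. This gives part 1, and part 2 is immediate.

For part 3, the bundle sums of any $x\in\mathcal Z(G)$ form an element $z\in\mathcal Z(H)$, and this is the unique $z$ with $x-\iota z\in\mathcal Z_0$. The vector $c$ is uniform among those that are even on all bundles and satisfy all constraints away from the centres. These vectors form a coset of $\mathcal Z_0$.

For part 4, let $q_e$ be the probability that $\iota(e)$ meets $S$. An edge of $G$ can lie on $\iota(e)$ for at most $\Delta$ edges $e$, so $\sum_eq_e\le\Delta p|S|$. Split $E(H)$ into $2\Delta$ matchings. The paths belonging to one matching are independent, so Hölder's inequality gives

$$\mathbb E\,\theta^{\lambda(S)}\le\prod_e\big(1+\theta^{2\Delta}q_e\big)^{1/(2\Delta)}\le\exp(\theta^{2\Delta}p|S|).\qquad∎$$

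### 6.2 A Tower of Grids and Its Local Solutions

Fix constants $d\ge4$ and $r\ge1$, and let $\ell$ be large. From now on, hidden constants may depend on $d$ and $r$. Put

$$t=\ell^{2d-6},\qquad s=t^r,\qquad w=\ell^2t,\qquad\Delta=2dr+4.$$

Let $G_{-1}$ and $\Gamma$ be the square grids of sides $\ell^{4d}$ and $\ell^{6d}$, and let

$$G_j=\Gamma\times I_\ell^{\,dj}\qquad(0\le j\le r).$$

All these graphs have maximum degree at most $\Delta$. Fix an odd charge on $G_r$, which induces odd charges on the others. Let $\rho_0,\dots,\rho_r$ be independent random substitutions, where $\rho_j$ maps assignments on $G_{j-1}$ to assignments on $G_j$. Here $\rho_0$ is of block type with $a=\ell^{2d}$, and the others are of product type.

Each vertex of $G_j$, $j\ge0$, lies *over* a vertex of $\Gamma$. For $U\subseteq V(\Gamma)$, let $E_j(U)$ be the set of edges of $G_j$ with an endpoint over $U$. For $j\ge1$, the *choices of $\rho_j$ over $U$* are those made at vertices over $U$ and at edges of $E_{j-1}(U)$.

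A set of vertices of a grid is *small* if it misses some row and some column. All sets used below have $O(tw)$ elements. Since $tw=\ell^{4d-10}$, they are small in either grid.

**Definition 6.2.** Let $U\subseteq V(\Gamma)$ be small. Flip the charge at one vertex of $G_r$ that lies over a row missing $U$. This makes all the systems solvable. The set $\mathcal L_j(U)$ of *local solutions* consists of the restrictions to $E_j(U)$ of the solutions on $G_j$.

For a small set $W\subseteq V(G_{-1})$, that is, a small set of blocks, we define *coarse solutions on $W$* in the same way. They are assignments to the edges of $G_{-1}$ touching $W$, obtained by flipping a charge in a row of blocks that misses $W$.

The choice of flipped vertex does not matter. Two candidates are joined by a path over free rows and a free column, and adding this path to a solution changes nothing on $E_j(U)$.

A coarse solution on $W$ *covers* $U$ if $U$ lies in the blocks of $W$.

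**Observation 6.3.**

1. *For small sets $U\subseteq U'$, a uniform element of $\mathcal L_j(U')$ restricts to a uniform element of $\mathcal L_j(U)$. In particular, every local solution extends to any small superset. The same holds for coarse solutions.*
2. *For $j\ge1$, $\rho_j$ maps $\mathcal L_{j-1}(U)$ into $\mathcal L_j(U)$, using only its choices over $U$.*
3. *If $U$ lies in the blocks of $W$, then $\rho_0$ maps coarse solutions on $W$ into $\mathcal L_0(U)$. For fixed $\iota$, random $c$ and a uniform coarse solution, the image is uniform.*

*Proof.* In each part, use the same flipped vertex on both sides. By Lemma 6.1(2), the flip does not affect the substitution on the edges in question. Now apply Lemma 6.1(1) and (3). ∎

## 7 Small Formulas Become Juntas

We first need a generating set for the cycle space in which no edge is used often.

**Lemma 7.1.** *Let $H=\Gamma_0\times I_\ell^{\,i}$, where $\Gamma_0$ is any subgraph of $\Gamma$ and $i\le dr$. Then $\mathcal Z(H)$ has a generating set in which each edge occurs at most $\Delta$ times.*

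*Proof.* We prove the bound $2i+4$ by induction. For $i=0$, take the boundaries of the faces.

For $H'\times I_\ell$, take the generators of $H'$ in the first layer, together with all squares formed by an edge of $H'$ and an edge of $I_\ell$. By adding squares, we can move all horizontal edges of a cycle to the first layer. No vertical edge then remains, since a topmost one would end in a vertex of degree one. So these elements generate. A horizontal edge is in at most two squares, and a vertical edge is in at most as many as the maximum degree of $H'$. ∎

**Lemma 7.2.** *There is a constant $J$ with the following property. Let $H$ be as in Lemma 7.1, let $G=H\times I_\ell^{\,d}$ carry a solvable charge, and let $f$ be a formula of size at most $t+1$ over $E(G)$. Let $E_f$ consist of the edges of $H$ at vertices whose clouds touch a variable of $f$. Then with probability at least $1-1/(2s)$, the function $h=f\circ\rho$ on the solutions on $H$ is determined by at most $J$ edges of $E_f$.*

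*Proof.* Fix base points in the two solution spaces, so that $f$ and $h$ become functions on $\mathcal Z(G)$ and $\mathcal Z(H)$. Every character $\kappa$ of a cycle space is the parity of some edge set. Let $\|\kappa\|$ be the least size of such a set, taken among the variables of $f$ for $G$, and within $E_f$ for $H$. Characters with no such set have Fourier coefficient zero.

By Theorem 4.1 and Parseval's identity, the characters with $\|\kappa\|>C_0u\sqrt{t+1}$ carry Fourier weight at most $4^{-u}$ in $f$. Put $\theta=\ell^{1/(2\Delta)}$. Then $\theta^{2\Delta}p\sqrt t=1/\ell$, so for large $\ell$,

$$\sum_\kappa\hat f(\kappa)^2\exp\big(\theta^{2\Delta}p\|\kappa\|\big)\le\sum_{u\ge0}4^{-u}2^{u+1}=4.\tag{7.1}$$

Fix $\iota$. The coefficient $\hat h(\kappa')$ is the sum of the $\hat f(\kappa)$ with $\kappa\circ\iota=\kappa'$, each multiplied by the value of $\kappa$ at a fixed translate of $c$. By Lemma 6.1(3), two distinct such characters differ on $\mathcal Z_0$, so their values are uncorrelated. Thus

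$$\mathbb E_c\,\hat h(\kappa')^2=\sum_{\kappa\circ\iota=\kappa'}\hat f(\kappa)^2.$$

If a set $S$ of variables of $f$ represents $\kappa$, then $\kappa\circ\iota$ is represented by the edges $e$ with $|\iota(e)\cap S|$ odd. These lie in $E_f$, so $\|\kappa\circ\iota\|\le\lambda(S)$. Lemma 6.1(4) and (7.1) now give $\mathbb E\sum_{\kappa'}\hat h(\kappa')^2\theta^{\|\kappa'\|}\le4$. By Markov's inequality, with probability at least $1-1/(2s)$,

$$\sum_{\kappa'}\hat h(\kappa')^2\theta^{\|\kappa'\|}\le8s\le\theta^K,\qquad\text{where }K=4\Delta dr.\tag{7.2}$$

Assume (7.2). Write an element of $\mathcal Z(H)$ as $\sum_iy_iC_i$, with the generators $C_i$ of Lemma 7.1, and view $h$ as a Boolean function of the free bits $y_i$. Distinct characters $\kappa'$ become distinct monomials, of degree at most $\Delta\|\kappa'\|$.

Let $m$ be the degree of this function, which we may assume is not constant. The Fourier coefficients of a $0/1$-valued function of degree $m$ are integer multiples of $2^{-m}$. Applying (7.2) to a monomial of degree $m$ gives $4^{-m}\theta^{m/\Delta}\le\theta^K$. For large $\ell$ we have $\theta^{1/(2\Delta)}\ge4$, and hence $m\le2\Delta K$.

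By Parseval's identity, $h$ has at most $4^m$ nonzero coefficients. By (7.2), each of the corresponding characters satisfies $\theta^{\|\kappa'\|}\le4^m\theta^K\le\theta^{2K}$. So we can take $J=2K\cdot4^{2\Delta K}$. ∎

We need this lemma after some values have been revealed. For a formula $f$ over $E(G_j)$, let $U(f)$ be the set of vertices of $\Gamma$ under the endpoints of its variables. A local solution $\alpha\in\mathcal L_0(Q)$ determines $\alpha_j\in\mathcal L_j(Q)$ through $\rho_1,\dots,\rho_j$.

Say that $f$ is *good at $(Q,\alpha)$* if $f\circ\rho_j$ agrees with a function of at most $J$ edges of $E_{j-1}(U(f))$ on all elements of $\mathcal L_{j-1}(Q\cup U(f))$ that extend $\alpha_{j-1}$. We call this function the *junta* of $f$. Otherwise $f$ is *bad*. Whether $f$ is good depends only on $\alpha$ and on the choices over $Q\cup U(f)$.

**Lemma 7.3.** *Let $j\ge1$ and $|f|\le t+1$, and let $Q\cup U(f)$ be small. Fix $\alpha\in\mathcal L_0(Q)$ and the choices of $\rho_1,\dots,\rho_j$ over $Q$. Then $f$ is bad at $(Q,\alpha)$ with probability at most $1/(2s)$.*

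*Proof.* Flip a charge over a row missing $Q\cup U(f)$. This does not change $f\circ\rho_j$. Delete the vertices over $Q$ from $G_j$, and absorb the known values $\alpha_j$ into $f$ and into the charges. Since $\alpha_j$ is a local solution, we get a solvable system on $H\times I_\ell^{\,d}$, where $H=(\Gamma-Q)\times I_\ell^{\,d(j-1)}$.

On the remaining edges, $\rho_j$ is distributed as the random substitution for this system. Indeed, the remaining choices are untouched, and the path of each deleted edge contributes a known multiple of itself, which we absorb into $c$. Inside each cloud, the new $c$ is uniform among the assignments that satisfy the new constraints away from the centre.

The local solutions in the definition of goodness come from solutions on $H$, so Lemma 7.2 applies. ∎

## 8 Subquadratic Formulas Become Shallow Decision Trees

### 8.1 Definition of the Trees

The nodes of our *decision trees* are pairs $(Q,\alpha)$ with $\alpha\in\mathcal L_0(Q)$, and the root has $Q=\emptyset$. To *query* $U$ is to branch over all extensions of $\alpha$ to $Q\cup U$. The *depth* is the largest value of $|Q|$. By Observation 6.3(1), a random walk from the root reaches a node $(Q,\alpha)$ with probability $1/|\mathcal L_0(Q)|$, which we call its *weight*.

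Given $\rho_1,\dots,\rho_r$ and a formula $\varphi$ of size at most $s$ over $E(G_r)$, we build a tree $\mathcal T_\varphi$. Set $\varphi_r=\varphi$, and carry out the following *stage* for $j=r,\dots,1$.

1. Cut $\varphi_j$ into pieces by Lemma 3.1, with parameter $t$.
2. While some piece is bad at the current node, take the first such piece $f$ and query $U(f)$. If a bad piece is found for the $\ell$th time in this stage, stop in a leaf labelled *abort*.
3. When all pieces are good, replace each piece in the skeleton by a formula of size $O(1)$ for its junta. The result is a formula $\varphi_{j-1}$ over $E(G_{j-1})$.

After the last stage, query $U(\varphi_0)$ and output the value of $\varphi_0$.

The formulas $\varphi_j$ depend on the branch. We always have $|\varphi_{j-1}|=O(|\varphi_j|/t+1)$, so $|\varphi_j|=O(t^j)$. In particular, every stage has at most $s$ pieces, and $|\varphi_0|=O(1)$. The depth of $\mathcal T_\varphi$ is $O(\ell t)$, which is at most $w$.

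### 8.2 Removing the Aborting Branches

**Lemma 8.1.** *The expected total weight of the abort leaves of $\mathcal T_\varphi$ is at most $r2^{-\ell}$.*

*Proof.* Take random substitutions and follow a random branch. We show that stage $j$ aborts with probability at most $2^{-\ell}$.

Condition on the node $(Q,\alpha)$ where the stage starts, on $\rho_{j+1},\dots,\rho_r$, and on the choices of $\rho_1,\dots,\rho_j$ over $Q$. These data determine that the stage starts at $(Q,\alpha)$, and they determine $\varphi_j$. The weight of the node does not depend on any choices. So the remaining choices keep their original distribution.

Fix a sequence $f_1,\dots,f_\ell$ of pieces, and put $Q_1=Q$ and $Q_{i+1}=Q_i\cup U(f_i)$. Extend $\alpha$ uniformly to $Q_\ell$, independently of the choices, and let $\alpha^{(i)}$ be the restriction to $Q_i$. The probability that the stage finds exactly this sequence is at most the probability that every $f_i$ is bad at $(Q_i,\alpha^{(i)})$.

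The first $i-1$ of these events are determined by $\alpha^{(i)}$ and the choices over $Q_i$. So by Lemma 7.3, all $\ell$ events hold with probability at most $(2s)^{-\ell}$. There are at most $s^\ell$ sequences. ∎

So far $\rho_0$ has not been used. Say that a leaf $(Q,\alpha)$ is *hit* if $\rho_0$ maps some coarse solution covering $Q$ to $\alpha$.

**Lemma 8.2.** *The probability that some abort leaf of $\mathcal T_\varphi$ is hit is at most $2r2^{-\ell}$.*

*Proof.* Fix the tree and a leaf $(Q,\alpha)$ of weight $\mu$. It suffices to consider coarse solutions $\beta$ on the set of blocks that meet $Q$. Fix the paths $\iota$ of $\rho_0$, and put $\lambda=\lambda(E_0(Q))$.

The map from $\beta$ to its image in $\mathcal L_0(Q)$ is affine and depends on at most $\lambda$ coordinates. So if the leaf is hit, a uniform $\beta$ is mapped to $\alpha$ with probability at least $2^{-\lambda}$. Averaged over $c$, this probability equals $\mu$, by Observation 6.3(3). Given $\iota$, the leaf is therefore hit with probability at most $2^\lambda\mu$.

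Lemma 6.1(4), for maximum degree 4, gives $\mathbb E\,2^\lambda\le\exp(2^8\ell^{-2d}\cdot4w)\le2$. Sum over the abort leaves and apply Lemma 8.1. ∎

## 9 Decision Trees Evaluate Frege Proofs

Consider a Frege derivation over $E(G_r)$ of line size at most $s$ and length less than $2^{\ell/2}$. It has at most $s2^{\ell/2}$ subformulas. By Lemma 8.2 and a union bound, we can fix $\rho_0,\dots,\rho_r$ so that no abort leaf of $\mathcal T_\psi$ is hit for any of these subformulas $\psi$.

### 9.1 The Trees Respect the Connectives

Through the substitutions, a coarse solution $\beta$ gives values to all edges, at every level, that have an endpoint over a covered vertex. We say that $\beta$ *decides* a tree if these values lead to a leaf while only covered vertices are queried. This leaf is then not an abort leaf.

We use two facts repeatedly.

- If $\beta$ decides a tree, then so do all its extensions, and so does its restriction to the blocks queried. All of them give the same value.
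- By Observation 6.3(1), we can extend $\beta$ to decide any given tree, adding no more blocks than the depth of the tree.

No coarse solution that we construct has more than $O(tw)$ blocks, so there is always room to extend.

Suppose that the nodes of a formula are labelled with trees. We say that $\beta$ *tests* a node if it decides the labels of the node and of its children and, in case the node is a variable, gives this variable a value. The test is *passed* if the value of the node's label is the one prescribed by its gate, variable or constant.

**Lemma 9.1.** *Label every subformula $\psi$ of the derivation with $\mathcal T_\psi$. Then all tests are passed.*

*Proof.* We use induction on $|\psi|$. Let $\beta$ test the root of $\psi$, and let $a$ be the prescribed value. We may assume that $\beta$ has $O(w)$ blocks. Let $\varphi_r=\psi,\varphi_{r-1},\dots,\varphi_0$ be the formulas on the branch of $\mathcal T_\psi$ that $\beta$ follows.

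We claim that each $\varphi_j$ has a labelling by trees of depth at most $w+2J(r-j)$ such that the root is labelled with the constant $a$, and all tests by extensions of $\beta$ are passed.

For $j=r$, label the root with $a$ and every other subformula $\xi$ with $\mathcal T_\xi$. The claim holds by the induction hypothesis and the definition of $a$.

To go from $\varphi_j$ to $\varphi_{j-1}$, recall that each fragment either is kept as a single binary gate, or is replaced by a formula in at most one hole and at most $2J$ variables. Let the root of the replacement keep the label of the corresponding cut node. Label each other new node with the tree that evaluates the label of the hole and these variables, and outputs the value that the node computes from them.

Let an extension of $\beta$ test a node of one replacement. Restrict it to $O(w)$ blocks, keeping $\beta$ and the test. Then extend it so that it decides all $O(t)$ old labels of the fragment, including those of the holes, and covers $U(f)$ for the pieces $f$ of the fragment. Neither step changes the outcome of the test.

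All old tests in the fragment are passed. So the label of the cut node has the value that the fragment computes from its variables and holes. The values at level $j-1$ form a local solution that agrees with the node where stage $j$ ended. Since all pieces were good there, each piece has the same value as its junta. By (3.1), the replacement computes the same value as the fragment. Hence all tests in the replacement are passed, which proves the claim.

Finally, extend $\beta$ to decide the $O(1)$ labels of $\varphi_0$. Since all tests are passed, $\varphi_0$ has the value $a$. This value is the output of $\mathcal T_\psi$. ∎

**Theorem 9.2.** *Consider axioms of size $O(1)$, each of which mentions only the edges at one vertex of $G_r$ and is implied by the constraint of that vertex. For large $\ell$, any Frege derivation of $0$ from such axioms in line size at most $\ell^{2r(d-3)}$ has length at least $2^{\ell/2}$.*

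*Proof.* Suppose that there is a shorter derivation, and fix the substitutions as above. We show by induction that for each line $\psi$, every coarse solution deciding $\mathcal T_\psi$ gives it the value $1$. We may assume that this solution has at most $w$ blocks.

If $\psi$ is an axiom, extend the solution to decide all its subformulas and to cover the vertex of $\Gamma$ under its vertex. The constraint of that vertex holds by Observation 6.3. So $\psi$ gets the value $1$ by Lemma 9.1.

If $\psi$ is inferred by a rule, extend the solution to decide the instances of all $O(1)$ subformulas of the scheme. By Lemma 9.1, their values are those of an ordinary truth assignment to the variables of the scheme. The premises have value $1$, so by soundness $\psi$ has value $1$.

But some coarse solution decides $\mathcal T_0$, and by Lemma 9.1 it gives the value $0$. This is a contradiction. ∎

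### 9.2 Proof of Theorem 1.1 and Optimality of the Result

*Proof of Theorem 1.1.* Choose $d$ and $r$ so that

$$\frac{2r(d-3)}{d(r+13)}>2-\varepsilon,$$

and put $\ell=\lfloor n^{1/(d(r+13))}\rfloor$. The graph $G_r$ has $O(\ell^{d(r+12)})$ edges, so it is a minor of the expander by Theorem 4.4. Enlarge the branch sets to a partition of the expander into connected sets $V_v$, one for each vertex $v$ of $G_r$. Give $v$ the total charge of $V_v$, and fix a rooted spanning tree of each $V_v$.

For each edge $e=uv$ of $G_r$, substitute its variable for one edge between $V_u$ and $V_v$. Set all other edges outside the spanning trees to $0$. For the tree edges of $V_v$, substitute the unique affine functions that satisfy all constraints in $V_v$ except the one at the root. These functions depend only on the at most $\Delta$ edges at $v$, so they have formulas of constant size. The constraint at the root becomes the constraint of $v$.

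This turns a refutation of $F_n$ into a derivation as in Theorem 9.2. It has the same length, and line size $O(n^{2-\varepsilon})\le\ell^{2r(d-3)}$. So the length is at least $2^{\ell/2}$. ∎

*Proof of Corollary 1.2.* The second item is Theorem 4.5, and the third follows from Theorem 1.1.

For the first item, let $A\oplus A'$ abbreviate $(A\wedge\neg A')\vee(\neg A\wedge A')$. Place the edges at distinct leaves of a complete binary $\oplus$-tree with $O(n)$ leaves. For an edge set $S$, let $\Pi_S$ be this formula with $x_e$ at the leaf of each $e\in S$, and $0$ at all other leaves. It has size $O(n^2)$.

If $S$ and $S'$ differ in one edge $e$, we can derive $\Pi_S\leftrightarrow(\Pi_{S'}\oplus x_e)$ by walking up from the leaf of $e$, using a fixed sound scheme at each level. This takes $O(\log n)$ steps. We can derive $\neg\Pi_\emptyset$ in the same way.

Now add the vertices to a set $U$ one at a time. Maintain the line stating that $\Pi_S$ equals the total charge of $U$, where $S$ is the set of edges leaving $U$. Each update follows by a fixed sound scheme from the previous line, three equivalences as above, and the four clauses of the new vertex. At the end we obtain $\Pi_\emptyset$, and hence $0$.

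The length is $O(n\log n)$. At any time, $O(1)$ lines of size $O(n^2)$ are in memory. ∎

## 10 Conclusion and Open Problems

We have shown that short Frege proofs cannot always be carried out in linear space. For Tseitin formulas over expanders, the length drops from exponential to nearly linear when the space reaches $n^{2-o(1)}$. By Theorem 4.3, the same example shows that the exponent $1/2$ in Theorem 1.3 cannot be lowered.

For random formulas we bound the total space, but not just the line size, since we know of no substitutions that shrink these formulas enough.

**Open Problem 1.** Do random 3-CNF formulas require exponential length in DAG-like Frege with line size $n^{2-\varepsilon}$?

If $\oplus$ is a connective, the refutation in Section 9.2 uses only linear space. Other formulas and other methods would be needed for that language.

**Open Problem 2.** Is there a superpolynomial lower bound on length for Frege refutations in linear space over the full binary basis?

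Finally, both of our proofs stop at the size where a line can compute the parity of all the variables. Going further would give a superquadratic lower bound on the size of Frege proofs.

**Open Problem 3.** Are there CNF formulas of size $n$ that require superpolynomial Frege length in total space $n^{2+\varepsilon}$?
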